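\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}

\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\LL{\mathbb L}
\newcommand\Gm{\mathbb G_m}
\newcommand\OO{\mathcal O}
\newcommand\oo{\mathfrak o}
\newcommand\kk{\mathbf k}
\newcommand\Loc{\mathbf{Loc}}
\newcommand\Hilb{\mathrm{Hilb}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\IC{\mathrm{IC}}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\lk{lk}
\DeclareMathOperator\Ver{Ver}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
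\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Exp{Exp}

\title{Langlands duality for Donaldson--Thomas cohomology\\ of $3$-manifolds in odd rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent{\bf Abstract.} The Donaldson--Thomas cohomology of the stack of $G$-local systems on a closed
oriented $3$-manifold has been conjectured to be unchanged when $G$ is replaced by its Langlands dual.
We prove this for every group isogenous to $\SL_n$ with $n$ odd, on every $3$-manifold whose rank $n$
representations are integral at the primes dividing $n$.

\medskip

The proof studies the Lagrangian intersection attached to a Heegaard splitting at these primes. It equates
a count of local systems weighted by their determinant with an unweighted count on a cyclic cover.

\medskip

We also prove a higher rank form of Hatcher's finiteness theorem for boundary slopes. It implies the
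conjecture for $\SL_3$ and $\PGL_3$ on all but finitely many Dehn surgeries on the figure-eight knot.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{Previous works}

\subsubsection*{Donaldson--Thomas cohomology of $3$-manifolds}

Let $M$ be a closed connected oriented $3$-manifold and $G$ a complex semisimple group. The derived stack
$\Loc_G(M)$ of $G$-local systems is $(-1)$-shifted symplectic \cite{PTVV}. A Heegaard splitting presents it
as an intersection of two Lagrangians, since restriction of local systems to a boundary is Lagrangian
\cite{Cal}. It has a canonical orientation \cite{NS}, and hence carries a perverse sheaf of vanishing
cycles $\varphi$ \cite{BBBJ}. We write
$$
DT^*_G(M):=H^*\big(\Loc_G(M),\varphi\big)\,.
$$
A closely related invariant for $\SL_2$ was defined by Abouzaid and Manolescu \cite{AM}. By the
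{\it BPS cohomology} $BPS^*_G(M)$ we mean the cohomology of the zeroth perverse cohomology sheaf of the
direct image of $\varphi$ on the character variety (see \cite{BDIKP}).

\subsubsection*{The duality conjecture}

Let $G^\vee$ be the Langlands dual group. The S-duality of Kapustin and Witten \cite{KW} led Ben-Zvi,
Gunningham, Jordan and Safronov to a duality conjecture for skein modules \cite[Conjecture 1.1]{Jo}, and to
the following cohomological companion of it:
\begin{quote}
{\it There are graded isomorphisms $DT^*_G(M)\cong DT^*_{G^\vee}(M)$ and $BPS^*_G(M)\cong BPS^*_{G^\vee}(M)$.}
\end{quote}
The first assertion is \cite[Conjecture 1]{Kau}. The second, which is credited to Safronov, is
\cite[Conjecture 10.3.27]{BDIKP} and \cite[Conjecture 6.2]{Dav}. Kaubrys \cite{Kau} proved the conjecture
for the $3$-torus and $G=\SL_p$ with $p$ prime, and further dual pairs on the $3$-torus are due to Hennecart
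and Kinjo (see \cite[\S6]{Dav}). For the product of a surface and a circle, the conjecture is tied in
\cite{BDIKP} to the topological mirror symmetry of Hausel and Thaddeus \cite{HT}. The comparison between
counts of $\SL_2$- and $\PGL_2$-representations was raised earlier by Curtis \cite{Cu}.

\subsection*{Main results}

\subsubsection*{Duality under an integrality hypothesis}

Let $p$ be a prime. A {\it $p$-field} is a field with a real valued non-archimedean valuation of residue
characteristic $p$; the field itself may have characteristic $0$ or $p$. A representation of a group over a
$p$-field is {\it integral} if all eigenvalues of all elements have valuation zero. We say that $M$ is
{\it $(n,p)$-integral} if every representation of $\pi_1(M)$ of rank $n$ over a $p$-field is integral. This
condition is in the spirit of Bass's groups of integral representation type \cite{Bass}.
Our main result is Theorem \ref{thm-main}:
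\begin{quote}
{\it Let $n$ be odd and let $M$ be $(n,p)$-integral for every prime $p$ dividing $n$. Then the duality
conjecture holds for $M$ and every group $G=\SL_n/\mu_r$.}
\end{quote}
We assume no transversality. The character scheme may be non-reduced, and reducible local systems may be
degenerate.

\subsubsection*{A transfer formula}

The proof does not compute either side. Let $N_m(M)$ be the virtual number of rank $m$ local systems with a
cyclic vector. For $a\in H_1(M,\ZZ)$, let $N_m(M;a)$ be the same count, with each local system weighted by
the determinant of its holonomy along $a$. If $a$ has order $d$, the linking form attaches to it a cyclic
cover $M_a\to M$ of degree $d$. The heart of the paper is Theorem \ref{thm-transfer}:
\begin{quote}
{\it If $d$ is odd and $M$ is $(m,p)$-integral for all $p\mid d$, then $N_m(M;a)=N_{m/d}(M_a)$.}
\end{quote}
Here is the idea when $d$ is a power of $p$. The determinant along $a$ is a $d$-th root of unity, and all
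such roots become equal modulo $p$. The counts attached to the different roots are intersection numbers inside one
hypersurface, and they would all agree if this hypersurface were smooth at $p$. By Poincar\'e duality on the
Heegaard surface, its singular points in characteristic $p$ are local systems induced from a cyclic cover of
degree $p$. We show that the discrepancy is exactly the corresponding count on that cover.

We measure the discrepancy with Hochster's theta invariant \cite{Ho}, and compute it by a form of Kn\"orrer
periodicity \cite{Kn}. The use of a symmetry of order $p$ in characteristic $p$ is reminiscent of the Smith
theory of Treumann and Venkatesh \cite{TV}. The shape of the formula is that of the endoscopic identities for
Higgs bundles \cite{HT,GWZ}.

\subsubsection*{Hyperbolic examples}

Theorem \ref{thm-slopes} gives a criterion for almost all Dehn fillings of a knot exterior to be
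$(n,p)$-integral. We check it in rank three for the figure-eight knot and obtain Corollary \ref{cor-eight}:
\begin{quote}
{\it The duality conjecture for $\SL_3$ and $\PGL_3$ holds on all but finitely many Dehn surgeries on the
figure-eight knot.}
\end{quote}
In type $A_{n-1}$ the conjecture is immediate when $H_1(M,\ZZ)$ is finite of order prime to $n$. The corollary covers
infinitely many hyperbolic manifolds with $3$-torsion in $H_1$. We know of no earlier non-trivial
verification on a hyperbolic manifold with $n\geq3$.

We do not prove the conjecture in full. Even $n$ and groups of other types are not treated, and we do not
claim that the integrality hypothesis can be removed.

\subsection*{Description of the paper}

Section 1 describes local systems with a cyclic vector as a Lagrangian intersection defined over $\ZZ$.
Section 2 proves the transfer formula. Section 3 deduces the duality theorem from it. Section 4 treats Dehn
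fillings.

\subsubsection*{Notation}

\begin{itemize}
\item $\pi=\pi_1(M)$, $A=H_1(M,\ZZ)$ and $\Pic=\Hom(A,\CC^*)$. The $n$-torsion subgroups are $A[n]$ and $\Pic[n]$.
\item If $A$ is finite, the linking form gives an isomorphism $A\to\Pic$,
$a\mapsto\varepsilon_a=\exp\big(2\pi i\lk(a,-)\big)$. For a subgroup $B\subset A$, the cover $M_B$ has fundamental group
$\bigcap_{b\in B}\ker\varepsilon_b$ and degree $|B|$. We put $M_a=M_{\langle a\rangle}$.
\item $\Ver:H_1(M)\to H_1(M')$ is the transfer to a finite cover. If both groups are finite, then
$\varepsilon_{\Ver a}$ is the restriction of $\varepsilon_a$. If the cover is cyclic of odd degree, then
$\det(\mathrm{Ind}\,V')=\det(V')\circ\Ver$.
\item $\nu$ is the Behrend function of a complex scheme \cite{Be}, and $\chi(X,h)$ is the Euler
characteristic of $X$ weighted by a constructible function $h$.
\item A space or a count indexed by a rank which is not an integer is empty, respectively zero.
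\end{itemize}

\section{Framed local systems}

\subsection{Recollection}

For a finitely generated group $\Pi$, let $\Hilb_m(\Pi)$ be the moduli scheme of pairs $(V,v)$, where $V$ is
a locally free module of rank $m$ with an action $\rho$ of $\Pi$, and $v$ is a vector whose translates span
$V$. It is quasi-projective over $\ZZ$. It is the quotient, by a free action of $\GL_m$, of the locus in
$\Hom(\Pi,\GL_m)\times\mathbb A^m$ which is semistable for the determinant. If $\Pi$ is free of rank $g$, it
is smooth with geometrically irreducible fibers of dimension $m^2(g-1)+m$. We write
$\Hilb_m(M)=\Hilb_m(\pi)$.

\begin{Lem}\label{lem-integral}
Let $M$ be $(n,p)$-integral and let $1\leq m\leq n$.
\begin{enumerate}
\item A connected cover of $M$ of degree $d$ is $(m,p)$-integral if $md\leq n$.
\item There are finitely many semisimple complex local systems of rank $m$ on $M$. In particular $A$ is finite.
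\item $\Hilb_m(M)$ is proper over $\ZZ_{(p)}$.
\end{enumerate}
\end{Lem}
\begin{proof}
For (1), induce to $\pi$ and add trivial summands. If (2) failed, some complex representation would have a
transcendental trace. A suitable isomorphism $\CC\cong\overline{\QQ}_p$ makes this trace non-integral, which
is a contradiction. The same argument shows that in characteristic zero all eigenvalues are algebraic numbers.

For (3) we use the valuative criterion. Let $(V,v)$ be a point over the fraction field of a discrete
valuation ring $\OO$ over $\ZZ_{(p)}$. All eigenvalues are units: by hypothesis if the residue characteristic
is $p$, and by algebraicity if it is $0$. The absolutely irreducible constituents of $V$ are then bounded, by
Burnside's theorem and the non-degeneracy of the trace form. As $\pi$ is finitely generated, $V$ itself is bounded
(rescale the off-diagonal blocks). So $\OO[\pi]v$ is a lattice, and it gives the required extension.
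\end{proof}

For a local system $E$ over any field, Poincar\'e duality and $\chi(M)=0$ give
\begin{equation}\label{eq-PD}
h^1(M,E)-h^0(M,E)=h^1(M,E^*)-h^0(M,E^*)\,.
\end{equation}

\subsection{The Lagrangian intersection attached to a Heegaard splitting}

\subsubsection{A smooth ambient scheme}

Let $M=U_1\cup_\Sigma U_2$ be a Heegaard splitting of genus $g\geq2$. Let $\Pi$ be the fundamental group of
$\Sigma$ minus a disc. It has standard free generators $\alpha_j,\beta_j$ and boundary loop $c=c_1\cdots c_g$,
where $c_j=\alpha_j\beta_j\alpha_j^{-1}\beta_j^{-1}$. Let $\theta:\Pi\to\ZZ$ send $\beta_1$ to $1$ and the
other generators to $0$. Up to sign, $\theta$ is the intersection number with $\alpha_1$.

Let $Y\subset\Hilb_m(\Pi)$ be the closed subscheme on which
$$
\rho(c)=1+vw
$$
for some covector $w$, which is then unique. It contains the smooth closed subschemes
$L_i=\Hilb_m(\pi_1U_i)$, of relative dimension $m^2(g-1)+m$, and $L_1\cap L_2=\Hilb_m(M)$ as schemes.

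Trivialize $V$, and consider a solution $(\rho,v,w)$ over a ring $S$, with $v$ cyclic. A tangent vector to
the space of all triples is $(z,\dot v,\dot w)$, where $z\in Z^1(\Pi,\End V)$ and
$\dot\rho(\gamma)=z(\gamma)\rho(\gamma)$. Put $C=\rho(c)$. Pairing the differential of $\rho(c)-1-vw$ with
$C^{-1}\xi$, for $\xi\in\End V$, gives the linear form
$$
\ell_\xi(z,\dot v,\dot w)=\tr\big(\xi z(c)\big)-wC^{-1}\xi\dot v-\dot wC^{-1}\xi v\,.
$$
We write $\gamma\cdot\xi=\rho(\gamma)\xi\rho(\gamma)^{-1}$. The next lemma is an explicit form of
Poincar\'e duality on $\Sigma$.

\begin{Lem}\label{lem-mult}
Let $\kappa\in S$. Then $\ell_\xi$ is the linear form $\kappa\tr z(\alpha_1)$ if and only if $\xi v=0$ and
$\gamma\cdot\xi=\xi+\kappa\theta(\gamma)$ for all $\gamma\in\Pi$.
\end{Lem}
\begin{proof}
Put $\xi_j=(c_1\cdots c_{j-1})^{-1}\cdot\xi$, so that $\tr(\xi z(c))=\sum_j\tr(\xi_jz(c_j))$. Dropping the
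index on $\alpha_j,\beta_j$, we have
$z(c_j)=(1-\alpha\beta\alpha^{-1})\cdot z(\alpha)+(\alpha-c_j)\cdot z(\beta)$.
The values of $z$ on the generators are arbitrary. Hence the terms in $z$ agree if and only if, for all $j$,
$$
\alpha\beta^{-1}\alpha^{-1}\cdot\xi_j=\xi_j-\kappa\theta(\beta)
\qquad\text{and}\qquad
\alpha^{-1}\cdot\xi_j=\beta\alpha\beta^{-1}\alpha^{-1}\cdot\xi_j\,.
$$
The first equation says $\alpha^{-1}\cdot\xi_j=\beta\alpha^{-1}\cdot\xi_j-\kappa\theta(\beta)$. Given the
first, the second says $\alpha^{-1}\cdot\xi_j=\beta\cdot\xi_j-\kappa\theta(\beta)$. Together they are
equivalent to $\alpha\cdot\xi_j=\xi_j$ and $\beta\cdot\xi_j=\xi_j+\kappa\theta(\beta)$, and then
$\xi_{j+1}=\xi_j$. The term in $\dot w$ vanishes if and only if $\xi v=0$. Finally, if $\xi$ kills $v$ and
commutes with $C=1+vw$, then $w\xi=0$, so the term in $\dot v$ vanishes too.
\end{proof}

For $\kappa=0$ the conditions force $\xi=0$, since $v$ is cyclic. Therefore {\it $Y$ is smooth over $\ZZ$,
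and its relative dimension is twice that of $L_i$}.

\subsubsection{Virtual counts}\label{sss-counts}

The variety $Y_\CC$ is symplectic. It is the quasi-Hamiltonian reduction \cite{AMM} of the fusion product of
$\Hom(\Pi,\GL_m)$ with Van den Bergh's space of pairs $(v,w)$ \cite{VdB}. On $L_i$ we have $w=0$, so Van den
Bergh's form and the fusion term vanish there. What remains is the cup product form of the closed surface
$\Sigma$, which vanishes on local systems extending over $U_i$ (see \cite[\S2.2.3 and \S3.1]{Cal}). Thus
$L_{1,\CC}$ and $L_{2,\CC}$ are Lagrangian.

For $a\in A$ we define
$$
N_m(M;a):=\chi\big(\Hilb_m(M)_\CC,\ \nu\cdot\det\rho(a)\big)\,,\qquad N_m(M):=N_m(M;0)\,.
$$
We only use this when $A$ is finite, in which case $\det\rho(a)$ is locally constant. By Behrend's theorem
\cite{Be}, the contribution to $L_1\cdot L_2$ of a proper, open and closed part $Z$ of the complex
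intersection has degree $\chi(Z,\nu)$.

\section{The transfer formula}

\begin{Thm}\label{thm-transfer}
Assume that $A$ is finite. Let $a\in A$ have odd order $d$, and let $M$ be $(m,p)$-integral for every prime
$p\mid d$. Then $N_m(M;a)=N_{m/d}(M_a)$.
\end{Thm}

\begin{Exa}
Let $\pi$ be the binary tetrahedral group and let $a$ generate $A=\ZZ/3$. In rank $3$ there is one point for
the sum of the three characters, and a plane $\mathbb P^2$ for the irreducible representation of dimension
$3$. There are also nine lines, whose weights add up to zero. So $N_3(M;a)=1+3=4$. This is the number of
characters of the quaternion group $\pi_1(M_a)$.
\end{Exa}

\subsection{A function which is critical only in characteristic $p$}

In this Subsection and the next one, $A$ is finite, $p$ is an odd prime, and $a$ has order $d=p^e>1$. We put
$\kk=\overline{\mathbb F}_p$ and work over its ring of Witt vectors $\oo$, with fraction field $K$. We fix an
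isomorphism $\overline K\cong\CC$.

\subsubsection{Choice of generators}

Let $I_i\subset H_1(\Sigma)$ be the kernel of the map to $H_1(U_i)$, so that $A=H_1(\Sigma)/(I_1+I_2)$. Lift
$a$ to $x\in H_1(\Sigma)$ and write $dx=x_1+x_2$ with $x_i\in I_i$. Then $\lk(a,-)=\pm\frac1d(x_1\cdot-)$.
As $a$ has order exactly $d$, the class $x_1$ is not divisible by $p$. Changing $x$ by an element of $I_1$
changes $x_1$ by an arbitrary element of $dI_1$. Since $g\geq2$ we may therefore take $x_1$ primitive, and choose
the standard generators so that $[\alpha_1]=x_1$.

The functions $u=\det\rho(\alpha_1)$ on $Y$ and $f=\det\rho(x)$ on $L_2$ satisfy
\begin{equation}\label{eq-u}
u|_{L_1}=1\,,\qquad u|_{L_2}=f^d\,.
\end{equation}

\subsubsection{The fixed locus}

The homomorphism $\theta\bmod p$ factors through $\pi$. It defines the subcover $M'\to M$ of $M_a$ of degree
$p$. Let $\zeta\in\mu_p$ act on $Y$ by $\rho\mapsto\zeta^\theta\rho$. This action preserves $L_1$, $L_2$ and
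$u$. Let $F\subset Y$ and $F_i=F\cap L_i$ be the fixed subschemes.

A point of $F$ is a point of $Y$ with a grading $V=\bigoplus_{i\in\ZZ/p}V_i$ such that $v\in V_0$ and
$\rho(\gamma)V_i=V_{i+\theta(\gamma)}$; the grading is unique when it exists. Thus $V$ is induced from $V_0$. The equation
of $Y$ says that $c$ acts trivially on $V_i$ for $i\neq0$, and as $1+vw$ on $V_0$. It follows that
{\it $(F,F_1,F_2)$ is the triple $(Y,L_1,L_2)$ in rank $m/p$ for the lifted Heegaard splitting of $M'$}.
In particular the normal bundle $\mathcal N$ of $F$ in $Y$ has twice the rank of the normal bundle
$\mathcal N_i$ of $F_i$ in $L_i$.

The maps $f:L_2\to\Gm$ and $f:F_2\to\Gm$ are flat. Indeed $x$ is non-zero in $H_1(U_2)$, and so is its transfer, so $f$
is non-constant on each fiber over $\oo$, and these fibers are integral schemes.

\begin{Lem}\label{lem-crit}
\begin{enumerate}
\item The zero scheme of $du$ on $Y_\kk$ is $F_\kk$. Hence the Hessian of $u$ is non-degenerate on
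$\mathcal N$ at every point of $F_\kk$.
\item At every $\kk$-point of $F_1\cap F_2$, the space $\mathcal N_1\cap\mathcal N_2$ has even dimension.
\end{enumerate}
\end{Lem}
\begin{proof}
We have $d\log u=\tr z(\alpha_1)$. By Lemma \ref{lem-mult}, $du$ vanishes at a point over a $\kk$-algebra if
and only if there is $\xi$ with $\xi v=0$ and $\gamma\cdot\xi=\xi+\theta(\gamma)$. In that case $\xi^p-\xi$
commutes with $\rho$ and kills $v$, so it is zero. Then $V_i=\ker(\xi+i)$ is a grading as above. Conversely a
grading gives such a $\xi$. The statement on the Hessian follows because $F_\kk$ is smooth.

The space in (2) is the part of non-zero weight in the tangent space
$\big(Z^1(\pi,\End V)\oplus V\big)/\End V$ of $\Hilb_m(M)$. Put $E_w=\bigoplus_i\Hom(V_i,V_{i+w})$. This is a
local system on $M$ with dual $E_{-w}$. The part of weight $w$ has dimension $h^1(E_w)-h^0(E_w)+m/p$. By
\eqref{eq-PD} the weights $w$ and $-w$ contribute equally, and $p$ is odd.
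\end{proof}

\subsection{Equidistribution away from the fixed locus}

Let $Z$ be an open and closed subscheme of $L_1\cap L_2$ which is proper over $\oo$. By \eqref{eq-u} we have
$f^d=1$ on $Z$. For $\zeta\in\mu_d(\overline K)$, let $n(\zeta)$ be the degree of the part of $L_1\cdot L_2$
supported on $Z_{\overline K}\cap\{f=\zeta\}$. Define $n^F(\zeta)$ in the same way from the intersection
$F_1\cdot F_2$ in $F$.

\begin{Prop}\label{prop-equi}
The number $n(\zeta)-n^F(\zeta)$ does not depend on $\zeta$.
\end{Prop}

\begin{proof}
Put $D=\{u=1\}\subset Y$ and $Z_0=(Z\cap F)_\kk$. We write $G_0$ for the Grothendieck group of coherent sheaves.

\medskip

{\it Step 1: the theta invariant.}
Let $\Lambda=\oo[f]/(f^d-1)$. For $0\leq j\leq e$, let $\Phi_j$ be the $p^j$-th cyclotomic polynomial, let
$\Psi_j=(f^d-1)/\Phi_j$, and let $\Lambda_j=\Lambda/\Phi_j$. Each $\Lambda_j$ is a discrete valuation ring
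with residue field $\kk$. For $i\neq j$ the length $c_{ij}$ of $\Lambda_i\otimes_\Lambda\Lambda_j$ is finite
and positive. The module $\Lambda_j$ has a free resolution with differentials
$\Phi_j,\Psi_j,\Phi_j,\dots$

Let $\mathcal V$ be a bounded coherent complex on the $\Lambda$-scheme $L_2\cap D$, supported on $Z$. In high
degrees the homology sheaves of $\mathcal V\otimes^{\mathbf L}_\Lambda\Lambda_j$ are $2$-periodic and are killed by a
power of $p$. Let $\Theta_j(\mathcal V)\in G_0(Z_\kk)$ be the class of the even one minus the class of the
odd one. It is additive in exact triangles.

We compute $\Theta_j(\mathcal H)$ for a sheaf $\mathcal H$. If $\mathcal H$ is killed by a power of $p$, it is
$[\mathcal H]-[\mathcal H]=0$. If $\mathcal H$ is a torsion-free $\Lambda_i$-module, it is
$[\mathcal H/\Phi_j\mathcal H]$ for $i\neq j$, and $-[\mathcal H/\Psi_j\mathcal H]$ for $i=j$. These sheaves
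generate the Grothendieck group. Hence
\begin{equation}\label{eq-laplace}
\Theta_j(\mathcal V)=\sum_{i\neq j}c_{ij}\big(\mathrm{sp}_i\mathcal V-\mathrm{sp}_j\mathcal V\big)\,,
\end{equation}
where $\mathrm{sp}_i\mathcal V$ is the specialization, over $\Lambda_i$, of the class of the part of
$\mathcal V[1/p]$ on which $\Phi_i=0$.

Now let $\mathcal V$ be the summand supported on $Z$ of
$\OO_{L_1}\otimes^{\mathbf L}_{\OO_D}\OO_{L_2\cap D}=\OO_{L_1}\otimes^{\mathbf L}_{\OO_Y}\OO_{L_2}$.
It is bounded because $Y$ is regular. We have $\chi(\mathrm{sp}_i\mathcal V)=n(\zeta)$ for any $\zeta$ of
order $p^i$. Define $\mathcal V^F$ and $\Theta_j(\mathcal V^F)\in G_0(Z_0)$ in the same way from $F,F_1,F_2$.
It is enough to prove that
\begin{equation}\label{eq-goal}
\chi\big(\Theta_j(\mathcal V)\big)=\chi\big(\Theta_j(\mathcal V^F)\big)\qquad\text{for all }j\,.
\end{equation}
Indeed, let $\delta_i$ be the value of $n-n^F$ on roots of order $p^i$. Then \eqref{eq-laplace} and
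\eqref{eq-goal} give $\sum_{i\neq j}c_{ij}(\delta_i-\delta_j)=0$. Taking $j$ with $\delta_j$ maximal shows
that all the $\delta_i$ are equal.

We record one more consequence of \eqref{eq-laplace}. Since $F_1$ and $F_2$ have complementary dimensions,
the Riemann--Roch theorem \cite[\S18.3]{Ful} shows that the class of $\mathcal V^F[1/p]$ is a rational
combination of classes of closed points. So the same is true of $\Theta_j(\mathcal V^F)$ in $G_0(Z_0)_\QQ$.

\medskip

{\it Step 2: localization.}
Let $L_2^j=\{\Phi_j(f)=0\}\subset L_2$. By flatness of $f$, the homology sheaves of
$\mathcal V\otimes^{\mathbf L}_\Lambda\Lambda_j$ are the sheaves $\mathcal Tor_*^{\OO_D}(\OO_{L_1},\OO_{L_2^j})$ along $Z$.
The same holds on $F$. By Lemma \ref{lem-crit}, $D$ is smooth over $\oo$ at the points of $Z_\kk\setminus F$.
So in high degrees these sheaves are supported on $Z_0$, and we may view $\Theta_j(\mathcal V)$ in $G_0(Z_0)$.
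If $Z_0$ is empty we are done. We assume that it is not; then $p\mid m$, and $f$ is $\mu_p$-invariant.

By Jouanolou's trick, the quasi-projective scheme $Y/\mu_p$ has a torsor under a vector bundle whose total
space is affine. Let $\varpi:Y^\sharp\to Y$ be its pull-back. The scheme $Y^\sharp$ is affine, it has an action of
$\mu_p$, and its fixed locus is $\varpi^{-1}(F)$. Put $Z_0^\sharp=\varpi^{-1}(Z_0)$. By homotopy invariance
\cite[\S7]{Qu}, $\varpi^*:G_0(Z_0)\to G_0(Z_0^\sharp)$ is bijective. We will find a line bundle $\mathcal L$
on the reduced scheme of $Z_0^\sharp$ such that
\begin{equation}\label{eq-knorrer}
\varpi^*\Theta_j(\mathcal V)=\mathcal L\otimes\varpi^*\Theta_j(\mathcal V^F)\,.
\end{equation}
The class $\varpi^*\Theta_j(\mathcal V^F)$ is a rational combination of classes of fibers of $\varpi$. These
fibers are affine spaces, on which $\mathcal L$ is trivial. Therefore \eqref{eq-knorrer} implies
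\eqref{eq-goal}.

\medskip

{\it Step 3: a Koszul factorization.}
Let $R$ be the completion of $\OO(Y^\sharp)$ along the ideal $\mathfrak a$ of $Z_0^\sharp$. Completion does not
change the high Tor modules. The ring $R$ is $\ZZ/p$-graded. Its degree zero part $R_0$ is complete along
$\mathfrak a\cap R_0$, with quotient $R/\mathfrak a$. The ideal $I$ of $F$ is generated by the
elements of non-zero degree, so that
\begin{equation}\label{eq-I2}
I\cap R_0\subset I^2\,.
\end{equation}
Let $J$ be the ideal of $L_1$. Lift each graded piece of the projective $R/\mathfrak a$-module
$J/\mathfrak aJ$ to a projective $R_0$-module. Call $P_0$ the lift in degree zero, and $P_1$ the sum of the
others. We get a graded map
$$
s=(s_0,s_1):(P_0\oplus P_1)\otimes_{R_0}R\longrightarrow J\,,
$$
which is surjective by Nakayama's lemma, and whose Koszul complex resolves $R/J$. Choose
$\sigma=(\sigma_0,\sigma_1)$ of degree zero with $s(\sigma)=u-1$. Then $s_0$ and $\sigma_0$ have coefficients in
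$R_0$, while $s_1$ and $\sigma_1$ have coefficients in $I$.

Let $R'$ be the quotient of $R$ defining $L_2^j$. By the standard resolution over a hypersurface
\cite[\S7]{Ei}, the high Tor modules of Step 2 are the even and odd homology of the $\ZZ/2$-graded complex
$$
\mathcal K=\textstyle\bigwedge P_0\otimes\bigwedge P_1\otimes R'\,,\qquad
\partial=\partial_0+\partial_1\,,\qquad\partial_i=\iota_{s_i}+\sigma_i\wedge-\,.
$$
Modulo $I$, the map $s_0$ cuts out $F_1$ in $F$, and $s_0(\sigma_0)=u-1$. So the high Tor modules on $F$ form the
homology $H$ of $\big(\bigwedge P_0\otimes R'/I,\partial_0\big)$.

Filter $\mathcal K$ by the powers of $I$. Since $\Phi_j(f)$ is not a zero divisor on $F_2$, we have
$\mathrm{gr}_IR'=(R'/I)\otimes\Sym\mathcal N_2^*$. The first page of the spectral sequence is therefore
$$
E_1=H\otimes\textstyle\bigwedge P_1\otimes\Sym\mathcal N_2^*\,.
$$
A cycle representing a class of $H$ has a lift of degree zero. By \eqref{eq-I2}, $\partial_0$ sends this lift
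into $I^2$. So the differential of $E_1$ is the linear part of $\partial_1$. This is Clifford
multiplication on $\bigwedge P_1$ by the tautological vector of $\mathcal N_2$, through the map
$$
(ds_1,d\sigma_1):\mathcal N\longrightarrow P_1^*\oplus P_1\,.
$$

\medskip

{\it Step 4: the pure spinor.}
At a point of $Z_0^\sharp$ we have $s=0$, and also $\sigma=0$ because $du=0$. The derivatives of $s_0$ and
$\sigma_0$ along $\mathcal N$ vanish for weight reasons. So the quadratic part of $u$ on $\mathcal N$ is the
pull-back of the hyperbolic form on $P_1^*\oplus P_1$. By Lemma \ref{lem-crit}(1) and equality of ranks, the
map $(ds_1,d\sigma_1)$ is an isomorphism. It sends $\mathcal N_1=\ker ds_1$ to $P_1$.

Thus $\mathcal N_2$ is a subbundle of half rank in $P_1^*\oplus P_1$. It is isotropic over the reduced scheme of
$Z_0^\sharp$, because $u|_{L_2}$ is a $p$-th power. It is also isotropic modulo the annihilator of $H$, because the
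differential of $E_1$ squares to zero.

Over any base on which $\mathcal N_2$ is isotropic, we can locally choose an isotropic complement. The spinor module
$\bigwedge P_1$ is then identified with $\bigwedge\mathcal N_2^*$, on which $\mathcal N_2$ acts by contraction.
So $\bigwedge P_1\otimes\Sym\mathcal N_2^*$ is locally the Koszul complex of the origin in $\mathcal N_2$. It is
locally homotopy equivalent to its homology. This homology is the line
$\mathcal L\subset\bigwedge P_1\otimes\Sym^0\mathcal N_2^*$ annihilated by $\mathcal N_2$. The parity of
$\mathcal L$ is that of $\dim(\mathcal N_2\cap P_1)$, which is even by Lemma \ref{lem-crit}(2).

Hence $E_2=H\otimes\mathcal L$, concentrated in filtration degree zero and with no shift of parity. The
filtration is complete, so $H(\mathcal K)\cong H\otimes\mathcal L$. Filtering $H$ by modules over the reduced
scheme gives \eqref{eq-knorrer}.
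\end{proof}

\subsection{Proof of the formula}

\begin{proof}[Proof of Theorem \ref{thm-transfer}]
We argue by induction on $d$, the case $d=1$ being trivial. Let $p\mid d$ and write $a=a_p+a'$, where
$a_p$ has $p$-power order and $a'$ has order prime to $p$. Apply the constructions above to $a_p$.
By Lemma \ref{lem-integral}, $\Hilb_m(M)$ is proper over $\oo$. The function $\det\rho(a')$ is a root of unity
of order prime to $p$, so its level sets are open and closed. On each level set, Proposition \ref{prop-equi}
gives $\sum_\zeta\zeta\,n(\zeta)=\sum_\zeta\zeta\,n^F(\zeta)$. We multiply by the value of $\det\rho(a')$ and add up.
Using \S\ref{sss-counts} for $M$ and for $M'$, we get
$$
N_m(M;a)=N_{m/p}(M';\Ver a)\,.
$$
If $p\nmid m$ this is zero, as required. Otherwise $M'$ is $(m/p,l)$-integral for all primes $l\mid d$, and in
particular $H_1(M')$ is finite. The character $\varepsilon_{\Ver a}$ is the restriction of $\varepsilon_a$. It
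has order $d/p$ and defines the cover $M_a\to M'$. The induction hypothesis finishes the proof.
\end{proof}

The group $\Pic$ acts on $\Hilb_m(M)_\CC$ by tensor product. For $a,b\in A$ we put
$$
N_m(a,b):=\chi\big(\Hilb_m(M)_\CC^{\,\varepsilon_b},\ \nu\cdot\det\rho(a)\big)\,,
$$
where $\nu$ is the Behrend function of the fixed scheme.

\begin{Cor}\label{cor-sym}
Let $n$ be odd and let $M$ be $(n,p)$-integral for all $p\mid n$. For $m\leq n$ and $a,b\in A[n]$, let $B$ be
the subgroup generated by $a$ and $b$. Then $N_m(a,b)=N_{m/|B|}(M_B)$. In particular $N_m(a,b)=N_m(b,a)$.
\end{Cor}
\begin{proof}
Let $d$ be the order of $b$. As above, induction identifies the fixed scheme with $\Hilb_{m/d}(M_b)_\CC$. So
$N_m(a,b)=N_{m/d}(M_b;\Ver a)$. If $d\mid m$, apply Theorem \ref{thm-transfer} to $M_b$, and note that the cover of $M_b$
attached to $\Ver a$ is $M_B$. If $d\nmid m$, both sides vanish.
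\end{proof}

\section{From counts to cohomology}

\begin{Thm}\label{thm-main}
Let $n=rs\geq3$ be odd, and let $M$ be $(n,p)$-integral for every prime $p\mid n$. Let $G=\SL_n/\mu_r$, so
that $G^\vee=\SL_n/\mu_s$. Then, for any orientations of the two stacks, there are isomorphisms of graded
vector spaces
$$
DT^*_G(M)\cong DT^*_{G^\vee}(M)\qquad\text{and}\qquad BPS^*_G(M)\cong BPS^*_{G^\vee}(M)\,.
$$
\end{Thm}

We keep these hypotheses throughout the Section, and we put $\Gamma=\Pic[n]$, a group of odd order. The character
varieties of $G$ and $G^\vee$ are finite, by Lemma \ref{lem-integral} and \eqref{eq-LocG} below. So
$BPS_G^*(M)=DT^0_G(M)$, and it is enough to prove the first isomorphism. The passage from framed counts
to unframed invariants follows the pattern of Joyce and Song \cite{JS}.

\subsection{Reduction to a symmetry of traces}

\subsubsection{A critical chart}

Let $\mathcal R=\Hom(\pi,\GL_n)_\CC$. The group $G$ is the quotient of $\{(g,z)\in\GL_n\times\Gm:\det g=z^s\}$ by the
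subgroup of elements $(t,t^r)$. Since $A$ is finite we have $H^2(M,\CC^*)=H^2(M,\CC)=0$, so lifting along this
central extension is unobstructed. Hence, as a classical stack,
\begin{equation}\label{eq-LocG}
\Loc_G(M)=\big[\{(\rho,\eta)\in\mathcal R\times\Pic:\det\rho=\eta^s\}\,/\,G\times\Pic\big]\,,
\end{equation}
where $\gamma\in\Pic$ acts by $(\rho,\eta)\mapsto(\gamma\rho,\gamma^r\eta)$.

For a semisimple local system $y$ of rank $|y|$, put
$$
T_y=H^1(M,\End y)\,,\quad G_y=\mathrm{Aut}(y)\,,\quad e_y=\dim T_y-\dim G_y\,,\quad X_y=T_y/\!\!/G_y\,,
$$
and let $q_y:[T_y/G_y]\to X_y$ be the quotient map. Let $\mathcal T$ be the variety of pairs $(\rho,t)$ with
$\rho\in\mathcal R$ semisimple and $t\in T_\rho$. It is a vector bundle over finitely many closed orbits, and
$[\mathcal T/\GL_n]=\coprod_{|y|=n}[T_y/G_y]$.

We use the local structure theorem for $(-1)$-shifted symplectic stacks with a good moduli space
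(\cite{BBBJ} combined with Luna's slice theorem; see \cite{BDIKP}). Near a closed point, such a stack is the
quotient by the stabilizer of the critical locus of an invariant function on the tangent space. The sheaf
$\varphi$ is the sheaf of vanishing cycles of this function, twisted by a $\ZZ/2$-local system which depends on
the orientation. Applied to $\Loc_{\PGL_n}(M)$, this gives a $(\GL_n\times\Pic)$-invariant holomorphic function
$W$ on a saturated neighbourhood of the zero section of $\mathcal T$, vanishing on that section, and an
equivariant isomorphism
\begin{equation}\label{eq-chart}
\mathrm{Crit}(W)\cong\mathcal R\,.
\end{equation}
The critical locus lies over the origins $0\in X_y$, since the character variety is finite.

By \eqref{eq-LocG} the same function gives a chart for every $G$. Each connected component of $\Loc_G(M)$
retracts onto the classifying stack of the stabilizer of its closed point. The group of components of this
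stabilizer is an extension of a subgroup of $\Gamma$ by a quotient of $\mu_s$, so it has odd order. The
$\ZZ/2$-local system is therefore trivial.

\subsubsection{Traces}

For $|y|=n$, put $\mathcal H_y=H^*\big([T_y/G_y],\varphi_W\QQ[e_y]\big)$, where $\varphi_W$ is normalized to
preserve perverse sheaves. Rational equivariant cohomology is insensitive to isogenies of connected groups.
So \eqref{eq-LocG} gives
$$
DT^*_G(M)\otimes H^*(B\Gm)[-1]\cong\Big(\bigoplus_{(y,\eta):\ \det y=\eta^s}\mathcal H_y\Big)^{\Pic}\,.
$$
For $a,b\in A[n]$, define a series in a variable $q$ by
$$
T(a,b):=\sum_{|y|=n,\ \varepsilon_by\cong y}\det y(a)\sum_j(-q)^j\tr\big(\varepsilon_b\mid\mathcal H_y^j\big)\,.
$$
An element of $\Pic$ fixes a pair $(y,\eta)$ only if its $r$-th power is trivial. The number of $\eta$ with
$\eta^s=\det y$ is $\sum_{a\in A[s]}\det y(a)$. Hence the Poincar\'e series of the space above, in the variable $-q$, is
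\begin{equation}\label{eq-average}
\frac1{|A|}\sum_{a\in A[s]}\ \sum_{b\in A[r]}T(a,b)\,.
\end{equation}
Replacing $G$ by $G^\vee$ exchanges $r$ and $s$. It remains to prove that $T(a,b)=T(b,a)$.

\subsection{Recollection on symmetric quivers}

Consider the quiver whose vertices are the irreducible local systems of rank at most $n$, with arrows given by
$\mathrm{Ext}^1$. It is finite, and it is symmetric by \eqref{eq-PD}. Its dimension vectors are the direct sums $y$ of
vertices, and $[T_y/G_y]$ is its stack of representations of dimension $y$. Direct sum makes
$X=\coprod_yX_y$ a commutative monoid, whose addition is a finite map. The group $\Gamma$ acts on all these
spaces by $(y,t)\mapsto(\gamma y,t)$.

Let $\IC_y$ be the perverse intersection complex of $X_y$ if there is a simple representation of dimension $y$,
and zero otherwise. The Poincar\'e--Birkhoff--Witt theorem of Davison and Meinhardt \cite[Theorems A and C]{DM},
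which builds on \cite{MR}, gives for the zero potential an isomorphism
\begin{equation}\label{eq-PBW}
\bigoplus_{y,j}{}^p\mathcal H^j\big(q_{y*}\QQ[e_y]\big)[-j]\cong
\Sym\Big(\bigoplus_{y\neq0}\IC_y\otimes H^*(B\Gm)[-1]\Big)\,.
\end{equation}
Here $\Sym$ refers to convolution on $X$. With the usual half Tate twists, the isomorphism holds for mixed Hodge modules.

The isomorphism \eqref{eq-PBW} is $\Gamma$-equivariant. Indeed it is built from the inclusion of the lowest
perverse cohomology, the first Chern class of the tautological determinant, and the Hall product, all of which are
preserved by $\Gamma$. The only choice is a sign twist of the product, given by a bilinear form modulo $2$ on
dimension vectors whose symmetrization is prescribed and $\Gamma$-invariant. Since $|\Gamma|$ is odd, we can make this form
invariant by summing it over $\Gamma$.

Let $H_y$ be the moduli space of pairs $(t,v)$, where $t\in T_y$, and $v$ is a vector in the fiber of $y$ which lies
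in no proper subrepresentation of $(y,t)$. This framed quiver moduli space is smooth of dimension $e_y+|y|$,
and the map $p_y:H_y\to X_y$ is projective. We repeat equivariantly a computation of \cite{MR}. Work in the completed
Grothendieck ring of $\Gamma$-equivariant mixed Hodge modules on $X$, with Lefschetz class $\LL$. Put
$\mathsf A_y=\LL^{-e_y/2}[q_{y!}\QQ]$ and $\mathsf B_y=\LL^{-e_y/2}[p_{y!}\QQ]$. Stratifying all pairs $(t,v)$ by the
subrepresentation generated by $v$ gives
$\sum\LL^{|y|}\mathsf A_y=\big(\sum\mathsf B_y\big)\big(\sum\mathsf A_y\big)$.
The Verdier dual of \eqref{eq-PBW} reads $\sum\mathsf A_y=\Sym\big(\sum\frac{\LL^{1/2}}{\LL-1}\IC_y\big)$. Therefore
\begin{equation}\label{eq-framed}
\sum_y\mathsf B_y=\Sym\Big(\sum_{y\neq0}\LL^{1/2}\,\frac{\LL^{|y|}-1}{\LL-1}\,\IC_y\Big)\,.
\end{equation}

An equivariant constructible complex on $X$ has, for each $\gamma\in\Gamma$, a trace function on the fixed
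locus $X^\gamma$. Families $h=(h_\gamma)_{\gamma\in\Gamma}$ of constructible functions on the $X^\gamma$ form a ring under
convolution. It has Adams operations $\psi^k$, where $(\psi^kh)_\gamma$ is the push-forward of $h_{\gamma^k}$ along
$$
X^{\gamma^k}\to X^\gamma\,,\qquad x\mapsto x\oplus\gamma x\oplus\cdots\oplus\gamma^{k-1}x\,.
$$
We set $\psi^kq=q^k$. On traces, $\Sym$ becomes $\Exp=\exp\big(\sum_k\psi^k/k\big)$ and $\LL^{1/2}$ becomes $-1$.

Let $\mathsf i_m$, $\mathsf b_m$ and $\mathsf a_m$ be the traces of the rank $m$ parts of $\bigoplus\IC_y$, of
$\sum\mathsf B_y$, and of $\sum_{y,j}(-q)^j\,{}^p\mathcal H^j(q_{y*}\QQ[e_y])$ respectively. Then \eqref{eq-framed} and
\eqref{eq-PBW} give
$$
\sum_{m\geq0}\mathsf b_m=\Exp\Big(-\sum_{m\geq1}m\,\mathsf i_m\Big)\,,\qquad
\sum_{m\geq0}\mathsf a_m=\Exp\Big(\frac{-q}{1-q^2}\sum_{m\geq1}\mathsf i_m\Big)\,.
$$
Eliminating the $\mathsf i_m$, we see that {\it $\mathsf a_n$ is a $\QQ(q)$-linear combination of monomials
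$\prod_j\psi^{k_j}\mathsf b_{m_j}$ with $\sum_jk_jm_j=n$}.

\subsection{Vanishing cycles of the monomials}

The function $W$ descends to a neighbourhood of the origin of $X_y$ when $|y|=n$. Let $\gamma=\varepsilon_b$. If $\gamma$ fixes
$y$, let $\mathrm{MF}_y^\gamma$ be the Milnor fiber of $W$ on $X_y^\gamma$ at the origin $0_y$. For a family of functions $h$ we put
$$
\mathcal E_{a,b}(h)=\sum_{|y|=n,\ \gamma y\cong y}\det y(a)\Big(h_\gamma(0_y)-\chi\big(\mathrm{MF}^\gamma_y,h_\gamma\big)\Big)\,.
$$
Vanishing cycles are perverse exact, and they commute with $q_{y*}$ because $q_y$ is approximated by projective
maps \cite[\S4]{DM}. Since $\mathrm{Crit}(W)$ lies over the origin, the perverse sheaf
$\varphi_W\,{}^p\mathcal H^j(q_{y*}\QQ[e_y])$ is supported there, and its stalk is $\mathcal H^j_y$. The
Lefschetz formula for an automorphism of finite order, applied to the Milnor fiber, gives
\begin{equation}\label{eq-T}
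T(a,b)=\mathcal E_{a,b}(\mathsf a_n)\,.
\end{equation}

\begin{Prop}\label{prop-mono}
If $\sum_jk_jm_j=n$, then
$\ \mathcal E_{a,b}\big(\prod_j\psi^{k_j}\mathsf b_{m_j}\big)=\prod_j(-1)^{m_j}N_{m_j}(k_ja,k_jb)$.
\end{Prop}
\begin{proof}
Let $H$ be the disjoint union, over all tuples $(y_j)$ with $|y_j|=m_j$ and $\gamma^{k_j}y_j\cong y_j$, of the smooth varieties
$\prod_jH_{y_j}^{\gamma^{k_j}}$. By the Lefschetz formula, the $\gamma$-component of our monomial is the
push-forward of the function $\prod_j(-1)^{e_{y_j}}$ along the proper map $H\to X^\gamma$. Vanishing cycles
commute with proper push-forward. Moreover, on a manifold $H$ the Behrend function of a critical locus is
$(-1)^{\dim H}\big(1-\chi(\text{Milnor fiber})\big)$, see \cite{Be}. So the left hand side equals
$$
\chi\Big(\mathrm{Crit}(W|_H),\ \nu\cdot(-1)^{\dim H+\sum_je_{y_j}}\cdot\det y(a)\Big)\,,
\qquad\text{where } y=\bigoplus_j\bigoplus_{i=0}^{k_j-1}\gamma^iy_j\,.
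$$
We identify the determinant, the sign and the critical scheme in turn.

{\it The determinant.} From $\gamma^{k_j}y_j\cong y_j$ we get $\gamma^{k_jm_j}=1$. As $\gamma$ has odd order, it follows that
$\gamma^{m_jk_j(k_j-1)/2}=1$. Hence $\det y(a)=\prod_j\det y_j(k_ja)$.

{\it The sign.} A point of $H_{y_j}^{\gamma^{k_j}}$ is represented by a pair $(t,v)$, which is fixed by a unique lift
$g_j$ of $\gamma^{k_j}$ to the fiber $V_j$ of $y_j$. This lift has the same odd order $d_j$ as $\gamma^{k_j}$. As a virtual representation of
$\langle g_j\rangle$, the tangent space of $H_{y_j}$ is $H^1(\End y_j)-H^0(\End y_j)+V_j$. The difference of the
first two terms is self-dual, by \eqref{eq-PD} applied to the eigenspaces of $g_j$ in $\End y_j$. The last term is a multiple of
the regular representation, since $\pi$ permutes its eigenspaces transitively. So the non-trivial eigenspaces have even
total dimension, and $\dim H\equiv\sum_j(e_{y_j}+m_j)$ modulo $2$.

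{\it The critical scheme.} Write $\CC^n=\bigoplus_jV_j^{\oplus k_j}$ with $V_j=\CC^{m_j}$. Given $g_j\in\GL(V_j)$ with
$g_j^{d_j}=1$, let $g\in\GL_n$ permute the $k_j$ copies of $V_j$ cyclically, with $g^{k_j}=g_j$ on each of them. Let
$S\subset\GL_n\times\Pic$ be the reductive group generated by $(g,\gamma)$ and by the torus which rescales the
summands separately. For an affine scheme $\mathcal X$ with an action of $\GL_n\times\Pic$, put
$$
H(\mathcal X)=\coprod_{(g_j)}\Big(\mathcal X^S\times\prod_jV_j^{g_j}\Big)^{ss}\Big/\prod_jZ(g_j)\,.
$$
The union is over conjugacy classes, $Z(g_j)$ is the centralizer in $\GL(V_j)$, and semistability is taken for the
product of the determinants of $\prod_j\GL(V_j)$. An $S$-fixed representation is block diagonal, and its blocks are
$\rho_j,\gamma\rho_j,\dots,\gamma^{k_j-1}\rho_j$ with $\rho_j$ fixed by $(g_j,\gamma^{k_j})$. Therefore
$$
H(\mathcal T)=H\qquad\text{and}\qquad H(\mathcal R)=\prod_j\Hilb_{m_j}(M)_\CC^{\,\gamma^{k_j}}\,.
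$$
Since $S$ is reductive and $W$ is invariant, $\mathrm{Crit}(W|_{\mathcal T^S})=\mathrm{Crit}(W)^S$ as schemes.
Critical schemes are also compatible with smooth pull-backs, hence with free quotients. Semistability is compatible with closed invariant
subschemes. So \eqref{eq-chart} gives $\mathrm{Crit}(W|_H)\cong H(\mathcal R)$.

The Proposition follows, because Behrend functions are multiplicative on products.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \eqref{eq-T} and Proposition \ref{prop-mono}, $T(a,b)$ is a polynomial in the numbers $N_m(ka,kb)$ with
$km\leq n$, whose coefficients do not depend on $a$ and $b$. Corollary \ref{cor-sym} gives $T(a,b)=T(b,a)$. So
\eqref{eq-average} is symmetric in $r$ and $s$. Dividing by the Poincar\'e series of $H^*(B\Gm)[-1]$, we find that $DT^j_G(M)$ and
$DT^j_{G^\vee}(M)$ have the same finite dimension for every $j$.
\end{proof}

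\section{Application: Dehn fillings}

\subsection{Finiteness of non-integral slopes}

Let $E$ be a compact connected oriented $3$-manifold whose boundary is a torus.

\begin{Def}
We say that $E$ is {\it $(n,p)$-small} if every rank $n$ representation of $\pi_1(E)$ over a $p$-field whose
restriction to $\pi_1(\partial E)$ is integral is itself integral.
\end{Def}

The next statement is a higher rank analogue of Hatcher's theorem \cite{Ha}. Its proof uses the relation in $K_2$
which, in rank two, is due to Cooper, Culler, Gillet, Long and Shalen \cite{CCGLS}.

\begin{Thm}\label{thm-slopes}
If $E$ is $(n,p)$-small, then all but finitely many Dehn fillings of $E$ are $(n,p)$-integral.
\end{Thm}
\begin{proof}
Fix a basis $\mu,\lambda$ of $\pi_1(\partial E)$. Suppose that we have distinct slopes $\mu^{a_k}\lambda^{b_k}$, $k\in\mathbb N$,
with $b_k\neq0$, and non-integral representations $\rho_k$ of the corresponding fillings. We may take them over algebraically closed
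$p$-fields $K_k$. Adding the summand $(\det\rho_k)^{-1}$, we may assume that they take values in $\SL_{n+1}$. We may also
assume that $\rho_k(\mu)$ and $\rho_k(\lambda)$ are upper triangular.

Fix a non-principal ultrafilter. Let $\mathbb K$ be the ultraproduct of the $K_k$. It has a valuation $\mathrm v$ with
values in the ultrapower ${}^*\mathbb R$. The $\rho_k$ define a representation $\rho:\pi_1(E)\to\SL_{n+1}(\mathbb K)$. Let $\mu_i$ and
$\lambda_i$ be the diagonal entries of $\rho(\mu)$ and $\rho(\lambda)$, and put $w_i=\mathrm v(\mu_i)$. The filling relations give
$\mathrm v(\lambda_i)=\tau w_i$, where $\tau=(-a_k/b_k)_k\in{}^*\mathbb R$. The element $\tau$ is transcendental over $\QQ$, because
the slopes are distinct. The $w_i$ are not all zero, because $E$ is $(n,p)$-small.

The torus $\partial E$ bounds, so its fundamental class maps to zero in $H_2(\SL(\mathbb K),\ZZ)=K_2(\mathbb K)$. This image
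does not change when we replace triangular matrices by their diagonal parts \cite{NeS}. By \cite[Lemma 8.3]{Mi} it is
therefore $\pm\sum_i\{\mu_i,\lambda_i\}$. The assignment $\{x,y\}\mapsto\mathrm v(x)\wedge\mathrm v(y)$ is well defined on $K_2(\mathbb K)$, because
$\mathrm v(x)$ and $\mathrm v(1-x)$ are equal unless one of them is zero. Hence
$$
\sum_iw_i\wedge\tau w_i=0\qquad\text{in }\textstyle\bigwedge^2_\QQ{}^*\mathbb R\,.
$$
Let $\Omega\neq0$ be the $\QQ$-span of the $w_i$. Choose a basis $(e_j)$ of it and write $w_i=\sum_jc_{ij}e_j$. The Gram
matrix $g_{jl}=\sum_ic_{ij}c_{il}$ is positive definite, and $\sum_{j,l}g_{jl}\,e_j\wedge\tau e_l=0$. Projecting this relation to
$\Omega\otimes({}^*\mathbb R/\Omega)$ shows that $\sum_lg_{jl}\tau e_l\in\Omega$ for every $j$. So $\tau\Omega\subset\Omega$, which forces
$\tau$ to be algebraic over $\QQ$. This is a contradiction.
\end{proof}

\subsection{The figure-eight knot}

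The trace calculation below is the one used by Heusener, Mu\~noz and Porti \cite{HMP} to describe the complex
character variety. We need it in every characteristic.

\begin{Prop}
The exterior of the figure-eight knot is $(3,p)$-small for every prime $p$.
\end{Prop}
\begin{proof}
The knot group is $\langle x,y,t\mid txt^{-1}=xy,\ tyt^{-1}=yxy\rangle$, with meridian $t$ and longitude
$\lambda=xyx^{-1}y^{-1}$. Take a rank three representation over a $p$-field with valuation ring $\OO$, and assume that it is integral on the
boundary. We use the same letters for the matrices. Note that $\det x=\det y=1$.

Put $\alpha=\tr x$, $\bar\alpha=\tr x^{-1}$, $\beta=\tr y$ and $\bar\beta=\tr y^{-1}$. In the knot group, $xy$ and
$(xy)^2y$ are conjugate to $x$, while $x^{-1}y$ and $xy^2$ are conjugate to $y$. For $g\in\SL_3$ we have
$g^2=\tr(g)g-\tr(g^{-1})+g^{-1}$. Applying this to $g=y$ in $\tr(xy^2)$, and to $g=xy$ in $\tr((xy)^2y)$, we find
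$$
(\alpha-1)(\beta-\bar\beta)=0\,,\qquad(\beta-1)(\alpha-\bar\alpha)=0\,.
$$
The dual representation gives the same equations with barred and unbarred letters exchanged. So either
$\alpha=\bar\alpha$ and $\beta=\bar\beta$, or $\alpha=\bar\alpha=1$, or $\beta=\bar\beta=1$.

The elements $P=\tr\lambda+\tr\lambda^{-1}$ and $Q=\tr\lambda\cdot\tr\lambda^{-1}$ lie in $\OO$. Lawton \cite{La} expresses them as
polynomials with integer coefficients in the traces of $x$, $y$, $xy$, $x^{-1}y$ and of their inverses. Since $\SL_3\times\SL_3$ is flat
over $\ZZ$, his identities hold over every field. They specialize as follows.
\begin{itemize}
\item Suppose $\alpha=\bar\alpha$ and $\beta=\bar\beta$. With $r=\alpha\beta$ and $s=\alpha+\beta$, we have
\begin{align*}
P&=r^2-2rs+2s^2-4r-3\,,\\
Q&=s^2(r-s)^2-2r^3+2r^2s-2rs^2+4s^3+10r^2-12rs-12s^2+24r+9\,.
\end{align*}
The leading forms $(r-s)^2+s^2$ and $s^2(r-s)^2$ have no non-trivial common zero over the residue field. Hence
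$r,s\in\OO$, and so $\alpha,\beta\in\OO$.
\item Suppose $\alpha=\bar\alpha=1$. Then $P=\beta\bar\beta-\beta-\bar\beta-1$ and $Q=\beta^3+\bar\beta^3-3\beta\bar\beta+2$.
So $s=\beta+\bar\beta$ satisfies the monic equation $s^3-3(s+1)(P+s+1)+2=Q$. Hence $s$ and $\beta\bar\beta$ lie in $\OO$, and so
do $\beta$ and $\bar\beta$.
\item Suppose $\beta=\bar\beta=1$. The formulas of the previous case hold with $\alpha$ in place of $\beta$.
\end{itemize}
In all cases the eight traces lie in $\OO$. For indeterminates $X,Y$, the characteristic polynomial of $Xx+Yy$ has coefficients, up to sign,
$$
\alpha X+\beta Y\,,\qquad\bar\alpha X^2+(\alpha\beta-\tr xy)XY+\bar\beta Y^2\,,\qquad
X^3+\tr(x^{-1}y)X^2Y+\tr(xy^{-1})XY^2+Y^3\,.
$$
By the Cayley--Hamilton theorem, $yx^2+xyx+x^2y$ and $y^2x+yxy+xy^2$ are thus $\OO$-linear combinations of shorter words.
Eliminating the subwords $yx^2$ and $y^2x$, we see that the algebra $\mathcal A=\OO\langle x,y\rangle$ is spanned by the
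words $x^i(yx)^jy^k$. By Cayley--Hamilton again we may take $i,j,k\leq2$, and $\mathcal A$ contains $x^{-1}$ and $y^{-1}$.
Finally, the eigenvalues of $t$ are units. So the image of the knot group lies in the finitely generated $\OO$-module
$\mathcal A+\mathcal At+\mathcal At^2$. It is bounded, and therefore integral.
\end{proof}

Combining this with Theorems \ref{thm-slopes} and \ref{thm-main}, we obtain:

\begin{Cor}\label{cor-eight}
For all but finitely many slopes, the Dehn surgery $M$ on the figure-eight knot satisfies
$DT^*_{\SL_3}(M)\cong DT^*_{\PGL_3}(M)$ and $BPS^*_{\SL_3}(M)\cong BPS^*_{\PGL_3}(M)$.
\end{Cor}

By Thurston's Dehn surgery theorem, all but finitely many of these manifolds are hyperbolic. The surgery of slope $k/l$ has
$3$-torsion in its first homology whenever $k$ is a non-zero multiple of $3$.

\section*{Concluding remarks}
\addcontentsline{toc}{section}{Concluding remarks}

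The proof of Theorem \ref{thm-main} gives more than the symmetry $T(a,b)=T(b,a)$. By Corollary \ref{cor-sym}, the series
$T(a,b)$ depends only on the subgroup generated by $a$ and $b$. It is therefore invariant under the whole of $\SL_2(\ZZ)$ acting
on pairs $(a,b)$, in line with S-duality.

The oddness of $n$ was used to trivialize orientations, to make \eqref{eq-PBW} equivariant, and to determine the signs
in Lemma \ref{lem-crit} and Proposition \ref{prop-mono}. The integrality hypothesis plays a different role.
It makes the Lagrangian intersection proper at the primes dividing $n$, so that no local system is lost under
reduction. The argument gives no information on local systems which are not integral at these primes.

Finally, our isomorphisms come from equalities of dimensions and are not canonical, and the proof of
Theorem \ref{thm-slopes} does not list the exceptional slopes.

\end{document}
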